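\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title{Positive stiffness of planar random surfaces with arbitrary even potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the free energy cost of tilting a random surface on the square lattice. For every even nearest neighbor potential of at least linear growth, we show that the surface tension grows at least quadratically away from zero tilt. The bound holds at every temperature and on every even torus, with no finite-volume error term. Heights may be real or integer, and the potential may be non-convex, non-monotone, discontinuous or infinite. The same argument gives a Gaussian domination inequality, from which we obtain the order of the maximum height. The proofs combine a finite-size estimate based on diagonal reflections with a perturbation lemma for transfer operators.

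\vskip 5mm
\textbf{Keywords}: Gradient model, surface tension, non-convex potential, reflection positivity
\end{abstract}

\section{Introduction}
\label{sec:intro}

Gradient models are the standard description of a fluctuating interface. Let $G$ be $\R$ with Lebesgue measure or $\Z$ with counting measure, and let $\T_L=(\Z/L\Z)^2$ with $L\geq4$ even. Given $b\in G^2$, consider the functions $\varphi:\Z^2\to G$ with $\varphi(0)=0$ and $\varphi(x+Le_i)=\varphi(x)+b_i$. Their increments $\nabla_i\varphi(x)=\varphi(x+e_i)-\varphi(x)$ are periodic, and their partition function is
\begin{equation}
\label{eq:model}
Z_L(b)=\int\exp\Big\{-\sum_{x\in\T_L}\sum_{i=1}^2V(\nabla_i\varphi(x))\Big\}\prod_{x\in\{0,\ldots,L-1\}^2\setminus\{0\}}d\varphi(x),
\end{equation}
where $V$ is an even potential that absorbs the inverse temperature. The surface tension at tilt $u=b/L$ is $\sigma_L(u)=-L^{-2}\log Z_L(Lu)$. We call the surface \textit{stiff} if $\sigma_L(u)-\sigma_L(0)\geq c|u|^2$ for small $u$, uniformly in $L$. Stiffness excludes both a spontaneous tilt and a degenerate minimum at zero. It is the thermodynamic side of the prediction that, whatever the shape of $V$, the surface fluctuates no more than a Gaussian free field \citep{bll75,vel06,mp22}.

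The convex case is well developed. When $V''$ is bounded away from zero and infinity, the surface tension is uniformly convex \citep{fs97,dgi00}. \cite{she05} proved strict convexity for general convex potentials, including integer-valued models. These arguments rely on log-concavity or on order-preserving couplings.

For non-convex potentials, the results on the surface tension are mostly perturbative. \cite{cdm09} and \cite{cd12} treated high temperatures by integrating out part of the field. \cite{akm16} and \cite{abkm19} treated low temperatures and small tilts by renormalization, for potentials with a single ground state. At intermediate temperatures new phenomena appear, such as the coexistence of phases with zero tilt \citep{bk07}. Gaussian fluctuation bounds in this regime were obtained for mixtures of centered Gaussians \citep{bs11}, for potentials with $V'(s)\geq\min\{\varepsilon s,(1+\varepsilon)/s\}$ on $(0,\infty)$ \citep{sel24}, and, together with a scaling limit, for potentials with $V'(s)\geq\alpha s$ and bounded $V''$ \citep{bcs26}. In all three cases $V$ increases with $|s|$. As far as we know, it was open whether the double well $V(s)=\beta(s^2-1)^2$ is stiff for all $\beta$, and even whether its limiting surface tension has a unique minimizer.

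We settle the stiffness question in two dimensions. $(i)$ We prove that every even potential of at least linear growth gives a stiff surface. $(ii)$ We prove that the field, averaged over plaquettes, satisfies Gaussian domination. The classical inequality of \cite{fss76} needs reflection positivity between sites, which fails for general $V$. $(iii)$ We deduce sub-Gaussian tails and a bound of order $\log L$ on the maximum, matching the lower bounds of \cite{mp15}.

Finer results are available for particular planar models. \cite{bw20} found the leading constant of the maximum for uniformly convex potentials. Convergence to the free field was recently proved for a range of six-vertex models \citep{dklm26} and for Lipschitz surfaces on the triangular lattice \citep{oai26}. Our conclusions are coarser, but they ask nothing of the shape of $V$.

Section \ref{sec:method} introduces the transfer operators and outlines the argument. Section \ref{sec:theory} states the theorems, Section \ref{sec:app} applies them to two examples, and Section \ref{sec:disc} describes what remains open. The proofs are in the appendices.

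\section{Method}
\label{sec:method}

Write $w=e^{-V}$. For even $m\geq4$, the transfer operator $T_m$ of a ring of $m$ sites acts on $L^2(G^m)$ with kernel
\begin{equation}
\label{eq:T}
T_m(s,t)=\prod_{y\in\Z/m\Z}w(t_y-s_y)\,w(s_{y+1}-s_y)^{1/2}\,w(t_{y+1}-t_y)^{1/2}.
\end{equation}
It is self-adjoint, but in general it is not positive semidefinite. We therefore work with its square, tilted by a field $h$:
\[
K_m(h)(s,t)=T_m^2(s,t)\exp\Big\{h\sum_y(t_y-s_y)\Big\},\qquad\rho_m(h)=\|K_m(h)\|^{1/m}.
\]
The goal is to find one constant $Y$ such that, for all $m$ and all small $h$,
\begin{equation}
\label{eq:goal}
\rho_m(h)\leq\rho_m(0)\,e^{Yh^2}.
\end{equation}
For a fixed $m$ such a constant is easy to obtain. We control its growth when $m$ is doubled, in three steps.

First, reflection in lattice lines shows that $\rho_m(h)$ is nonincreasing in $m$. This observation underlies the transfer matrix bounds of \cite{cw98}.

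Second, at zero field the decrease is small: $\rho_m(0)\leq\rho_{2m}(0)\exp(Cm^{-7/6})$. Together with the first step, \eqref{eq:goal} at size $m$ then gives
\begin{equation}
\label{eq:offset}
\|K_{2m}(h)\|\leq\|K_{2m}(0)\|\exp(\eta_m+2mYh^2),\qquad\eta_m=O(m^{-1/6}).
\end{equation}
To prove the zero-field estimate, we repeatedly double a right triangle by reflection. The geometry is that of corner transfer matrices \citep{bax82} and of the tensor renormalization group \citep{ln07}. The excess free energy of a triangle could a priori double at each step. We show that it grows by a factor of at most $4/3$, which is smaller than the growth factor $\sqrt2$ of the side length. The proof uses the fact that chessboard estimates define a norm \citep{fils78,hat10}, and a group averaging of the kind introduced by \cite{wer89}.

Third, we remove the offset $\eta_m$ from \eqref{eq:offset}. Since $K_{2m}(0)$ is positive semidefinite and its derivative in $h$ is skew-adjoint, the norm is approximately convex in $h^2$. Removing the offset therefore multiplies $Y$ by only $1+C\sqrt{\eta_m}$, and the product of these factors over dyadic $m$ converges.

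The second step has to use the symmetry between the two axes. Suppose that horizontal increments must be $\pm1$ and vertical increments must be $0$. Then $Z_L(b_1,0)$ is a binomial coefficient and the surface is not stiff, although all reflections in lattice lines are available.

\section{Theory}
\label{sec:theory}

We first treat tilted surfaces and then the fluctuations at zero tilt. Both results use the same assumption.

\begin{assumption}
\label{as1}
The function $V:G\to\R\cup\{+\infty\}$ is Borel, even, and finite on a set of positive measure. For some $a>0$, the function $V(s)-2a|s|$ is bounded below.
\end{assumption}

Assumption \ref{as1} is preserved when $V$ is multiplied by a positive constant, so it places no restriction on the temperature. It implies that $0<Z_L(0)<\infty$ (Lemma \ref{lem:basic}).

\subsection{Stiffness at zero tilt}

\begin{theorem}
\label{thm1}
Under Assumption \ref{as1} there is a constant $c>0$, depending only on $V$, such that for all even $L\geq4$ and all $b\in G^2$,
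\[
Z_L(b)\leq Z_L(0)\exp\big(-c\min\{|b|^2,\,L|b|\}\big).
\]
Equivalently, $\sigma_L(u)-\sigma_L(0)\geq c\min\{|u|^2,|u|\}$ whenever $Lu\in G^2$.
\end{theorem}

The bound passes to every limit of $\sigma_L$, so the infinite-volume surface tension has a unique and nondegenerate minimum at zero. Theorem \ref{thm1} is stronger than this consequence, because it also detects a height difference $b$ of order one across an arbitrarily large torus.

Neither regime can be improved. If $G=\R$ and $V''\leq M$, the Cauchy--Schwarz inequality gives $Z_L(b)=\sqrt{Z_L(b)Z_L(-b)}\geq Z_L(0)e^{-M|b|^2/2}$. If $G=\R$ and $V(s)=|s|$, the triangle inequality gives $Z_L(b)\geq Z_L(0)e^{-L(|b_1|+|b_2|)}$.

\subsection{Gaussian domination and the maximum}

Let $P$ and $\E$ refer to the probability measure defined by \eqref{eq:model} with $b=0$. Denote the plaquette averages of the field by
\[
\psi(x)=\tfrac14\big\{\varphi(x)+\varphi(x+e_1)+\varphi(x+e_2)+\varphi(x+e_1+e_2)\big\},
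\]
and the graph distance from $0$ to $x$ in $\T_L$ by $\|x\|$.

\begin{theorem}
\label{thm2}
Under Assumption \ref{as1} there are constants $c,C>0$, depending only on $V$, such that the following hold for all even $L\geq4$.
\begin{itemize}
\item For all functions $g_1,g_2:\T_L\to[-a/2,a/2]$,
\begin{equation}
\label{eq:gd}
\E\exp\Big\{\sum_{x,i}g_i(x)\nabla_i\psi(x)\Big\}\leq\exp\Big\{C\sum_{x,i}g_i(x)^2\Big\}.
\end{equation}
\item For all $x\in\T_L$ and $t>0$,
\begin{equation}
\label{eq:tail}
P(|\varphi(x)|\geq t)\leq C\exp\Big(-c\min\Big\{\frac{t^2}{\log(2+\|x\|)},\,t\Big\}\Big).
\end{equation}
\item The maximum satisfies $\E\max_x|\varphi(x)|\leq C\log L$.
\end{itemize}
\end{theorem}

Averaging over plaquettes removes the checkerboard mode of the field, which our method does not control. For real heights, Theorem 1.1 of \cite{mp15} gives $P(\max_x|\varphi(x)|\geq c\log L)\geq1/2$ when $V$ is twice continuously differentiable on $\R$, or on a symmetric interval outside of which it is infinite. For these potentials, under Assumption \ref{as1}, the expected maximum is thus of exact order $\log L$.

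\section{Applications}
\label{sec:app}

\subsection{The double well}

Let $G=\R$ and $V(s)=\beta(s^2-1)^2$. The planes with slopes $(\pm1,\pm1)$ are ground states, and so is $f_1(x_1)+f_2(x_2)$ for any two walks with steps $\pm1$. Hence a small tilt costs no energy at zero temperature. Theorem \ref{thm1} shows that for every finite $\beta$ it costs a free energy of at least $c(\beta)|u|^2$ per site. The expected maximum is of order $\log L$ for every $\beta$.

\subsection{Height functions with prescribed steps}

Let $G=\Z$, and let $V$ be zero on a nonempty finite symmetric set $\Sigma$ and infinite elsewhere. Then $Z_L(b)$ counts the height functions with increments in $\Sigma$, and it vanishes unless $|b|=O(L)$. Theorem \ref{thm1} gives $Z_L(b)\leq e^{-c|b|^2}Z_L(0)$ for all $b$. This includes Lipschitz functions with any Lipschitz constant. It also includes sets with irregular gaps, such as $\Sigma=\{\pm2,\pm3\}$, to which convexity arguments do not apply.

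\section{Discussion}
\label{sec:disc}

We showed that planar surfaces with even nearest neighbor potentials are stiff, and that at zero tilt their exponential moments are dominated by those of a free field. The proofs use only lattice reflections and the decay of $e^{-V}$. The resulting constants are far from sharp.

One question that we leave open is the case of dimension $d\geq3$. The first and third steps of Section \ref{sec:method} carry over. However, the offset in \eqref{eq:offset} then refers to a cross-section with $m^{d-1}$ sites, and our estimate does not show that it tends to zero.

A second question concerns other boundary conditions and other tilts. Theorem \ref{thm1} compares each tilt with zero, and says nothing about strict convexity away from the origin. Theorem \ref{thm2} is proved only on the torus.

\appendix

\section{Notation for proofs}

Adding a constant to $V$, we assume that $w(s)\leq e^{-2a|s|}$, and we set $\omega(s)=e^{-a|s|}$. The constants $c,C$ depend only on $V$ and may change from line to line. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_q$ for the Schatten norm.

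For complex $z$, let $T_m(z)$ have kernel $T_m(s,t)\exp\{z\sum_y(t_y-s_y)\}$, so that $K_m(z)=T_m(z)^2$. When $|\re z|\leq a$, this kernel is at most $\prod_y\omega(t_y-s_y)$ in modulus, so $\|T_m(z)\|\leq C^m$. The family $K_m(z)$ is analytic for $|\re z|<2a$ and satisfies
\begin{equation}
\label{eq:K}
K_m(0)\geq0,\qquad K_m(h)^*=K_m(-h)\ \text{ for real }h,\qquad\|K_m(z)\|\leq\|K_m(\re z)\|.
\end{equation}

For an integer $N$, let $S_N=G\cap[-N,N]$, with measure $|S_N|$. Let $T_m^N(z)$ be the restriction of the kernel $T_m(z)$ to $S_N^m$, and put $T_m^N=T_m^N(0)$ and $K_m^N(z)=T_m^N(z)^2$. These operators are Hilbert--Schmidt and $K_m^N$ satisfies \eqref{eq:K}. For real $h$ the kernels are nonnegative, so their operator norms increase to those without cutoff as $N\to\infty$. We use two elementary facts.
\begin{itemize}
\item[(F1)] In \eqref{eq:model}, replace the condition $\varphi(0)=0$ by the condition that $\varphi\in S_N$ on a fixed finite set $B$ containing a fundamental domain. Integrating over the common shift of the heights multiplies the original integrand by $(|S_N|-\max_B\varphi+\min_B\varphi)_+$. After division by $|S_N|$, the new integral therefore increases to the original one as $N\to\infty$. The same holds if the integrand is multiplied by a nonnegative function of the increments.
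\item[(F2)] On a connected graph with $n$ vertices and heights in $S_N$, the integral of the product of $\omega$ over the edges is at most $|S_N|C^n$. To see this, keep only a spanning tree.
\end{itemize}
In particular, $Z_L^N:=\tr(T_L^N)^L$ satisfies $Z_L^N/|S_N|\uparrow Z_L(0)$.

A \textit{tile function} is a bounded real measurable function of variables attached to the four corners and the four sides of a square, each ranging over a finite measure space. For even $n$ and $m$, cover a torus by $n$ columns and $m$ rows of squares. Adjacent squares are mirror images of each other and share the variables on their common side and its endpoints. If a tile function $F_{ij}$ is placed on square $(i,j)$, we write $[F_{ij}]$ for the integral of the product over all variables. When all $F_{ij}$ equal $F$, we set $\|F\|_{n,m}=[F_{ij}]^{1/(nm)}$.

For an edge weight $v$, the tile function $\Pi_v$ is the product of $v^{1/2}$ over the four edges of a plaquette, viewed as a function of the four corner spins.

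\section{Auxiliary lemmas for the proof of Theorem \ref{thm1}}

The first lemma is the chessboard estimate of \cite{fils78}, in the form that we need.

\begin{lemma}
\label{lem:chess}
The quantity $\|F\|_{n,m}$ is nonincreasing in $n$ and in $m$, and
\[
|[F_{ij}]|\leq\prod_{i,j}\|F_{ij}\|_{n,m},\qquad\|F+F'\|_{n,m}\leq\|F\|_{n,m}+\|F'\|_{n,m}.
\]
If $R$ is the integral operator defined by one column of $m$ copies of $F$, then $\|F\|_{n,m}^m=\|R\|_n$, which tends to $\|R\|$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Integrating out the variables inside column $i$ gives a Hilbert--Schmidt operator $R_i$, and $[F_{ij}]=\tr(R_1R_2^*R_3R_4^*\cdots)$. By H\"older's inequality this is at most $\prod_i\|R_i\|_n$ in modulus. Moreover, $\|R_i\|_n^n=\tr(R_iR_i^*)^{n/2}$ is the value of the array in which every column is a copy of column $i$. Repeating the argument for rows gives the first inequality. The second follows from it by expanding $\|F+F'\|_{n,m}^{nm}$ multilinearly. The remaining claims hold because Schatten norms decrease to the operator norm.
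\end{proof}

\begin{lemma}
\label{lem:basic}
For even $m\geq4$ and $|h|\leq a$, the following hold.
\begin{itemize}
\item[(a)] The quantity $\rho_m(h)$ is nonincreasing in $m$.
\item[(b)] We have $\|T_m\|\geq c^m$ and $c^{m^2}\leq Z_m(0)\leq C^{m^2}$.
\item[(c)] For $m$ large enough and $N=m^3$, we have $\|T_m\|\leq(1+C/m)\|T_m^N\|$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Take heights in $S_N$ on the rectangle $\{0,1,2\}\times\{0,1\}$. Let $F$ be the product of its two plaquette weights $\Pi_w$ and of $\exp\{\frac h2\sum_{y=0}^1(\varphi(2,y)-\varphi(0,y))\}$. This is a tile function, with the two middle heights as side variables, and its column operator is $K_m^N(h)$. By Lemma \ref{lem:chess}, $\|K_m^N(h)\|^{1/m}$ is nonincreasing in $m$. Now let $N\to\infty$.

(b) Choose $N_0$ so that the symmetric operator $J$ with kernel $w(s-t)^{1/2}$ on $S_{N_0}$ is nonzero. Then $\int\Pi_w=\tr J^4>0$. Lemma \ref{lem:chess}, with one tile equal to $\Pi_w$ and the others equal to $1$, gives $\|\Pi_w\|_{n,m}\geq|S_{N_0}|^{-3}\tr J^4$. The column operator of $\Pi_w$ is $T_m^{N_0}$. The claims follow from this, (F1) and (F2).

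(c) Let $v(s)=w(s)1\{|s|\leq\sqrt m\}$, and define $\widetilde T$ by \eqref{eq:T} with $v$ in place of $w$. Pointwise, $\Pi_w\leq\Pi_v+e^{-a\sqrt m/2}\Pi_\omega$. Apply the triangle inequality of Lemma \ref{lem:chess}, and let first $n$ and then the cutoff tend to infinity. This gives
\[
\|T_m\|^{1/m}\leq\|\widetilde T\|^{1/m}+Ce^{-a\sqrt m/2}.
\]
By (b), it follows that $\|T_m\|\leq(1+C/m)\|\widetilde T\|$ for large $m$.

If $\widetilde T(s,t)>0$, the $2m$ coordinates of $(s,t)$ lie in an interval of length $m^2$. For $f\geq0$ and $\beta\in G$, let $f_\beta$ be the restriction of $f$ to $(\beta+S_N)^m$. By translation invariance and $v\leq w$,
\[
(|S_N|-m^2)\langle f,\widetilde Tf\rangle\leq\int\langle f_\beta,\widetilde Tf_\beta\rangle\,d\beta\leq\|T_m^N\|\int\|f_\beta\|^2d\beta\leq|S_N|\,\|T_m^N\|\,\|f\|^2.
\]
The kernel $\widetilde T$ is symmetric and nonnegative, so $(1-1/m)\|\widetilde T\|\leq\|T_m^N\|$.
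\end{proof}

The next lemma is the finite-size estimate. It concerns a general spin space.

\begin{lemma}
\label{lem:size}
Let $S$ be a standard probability space and let $v:S\times S\to[0,1]$ be symmetric and measurable, with $\int\Pi_v>0$. Put $p=\inf_{n,m}\log\|\Pi_v\|_{n,m}$ and $\gamma=\log_2(16/9)<5/6$. Then $\log\int\Pi_v\leq p\leq0$, and for every power of two $m\geq4$,
\[
\log\|\Pi_v\|_{m,m}\leq p+C(1+|p|)\,m^{\gamma-2},
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Place $\Pi_v$ on a finite set $\mathcal P$ of plaquettes of $\Z^2$, and $1$ on the other plaquettes of a large torus. Applying Lemma \ref{lem:chess} and letting the torus grow, we get
\begin{equation}
\label{eq:plaq}
\int\prod_{\mathcal P}\Pi_v\leq e^{p|\mathcal P|}.
\end{equation}
A single plaquette gives the lower bound on $p$, and $v\leq1$ gives the upper bound.

\textit{Triangles.} Call a line a mirror if its equation is $x_1=j$, $x_2=j$ or $x_1\pm x_2=j$, with $j\in\Z$. Reflection in a mirror is an automorphism of $\Z^2$, and every edge lies in one of the two closed half-planes. For $k\geq1$, let $\Delta_k$ be an isosceles right triangle of area $2^k$ with corners in $\Z^2$. Its legs are parallel to the axes for odd $k$, and to the diagonals for even $k$. All its sides lie on mirrors. Together with its reflection in a leg, it forms a copy of $\Delta_{k+1}$. Together with its reflection in the hypotenuse, it forms a square whose two diagonals are mirrors.

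We define the weight of such a triangle or square as follows. Delete its corners and the edges incident to them. Multiply $v^{1/2}$ over the remaining edges on the boundary and $v$ over its other edges, and integrate over the interior spins. Let $\tau(x,y,z)$ be the weight of $\Delta_k$. Here $x$ and $y$ are the spins on the two legs, listed from the acute corners, and $z$ denotes the spins on the hypotenuse. Put $W_k=\int\tau^2$. We will prove that
\begin{equation}
\label{eq:rec}
W_{k+1}\leq3\,W_k^{4/3}E_k^{2/3},\qquad E_k:=\exp\{p(2^{k+1}-4)\}.
\end{equation}

Let $A$ be the operator with kernel $A(x,x')=\int\tau(x,y,z)\tau(x',y,z)\,dy\,dz$. It is positive semidefinite with trace $W_k$. Let $(f_i)$ be a real orthonormal eigenbasis, and let $\alpha_i$ be the eigenvalue of $f_i$. If $A$ has a kernel, we split the sums below accordingly, so that $\alpha_1\geq\alpha_2\geq\cdots$ lists the positive eigenvalues first. The function $\int\tau(x,y,z)\tau(x,y',z')\,dx$ is the weight of $\Delta_{k+1}$ with one more site deleted, the midpoint of the hypotenuse. Deleting a site can only increase a weight, so
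\begin{equation}
\label{eq:next}
W_{k+1}\leq\int\Big(\int\tau(x,y,z)\tau(x,y',z')\,dx\Big)^2dy\,dz\,dy'\,dz'=\sum_i\alpha_i^2.
\end{equation}

\textit{The two diagonals.} Label the corners of the square $P_0,P_1,P_2,P_3$ in cyclic order, and let side $i$ join $P_{i-1}$ to $P_i$, with $P_4=P_0$. Let $x_i$ be the spins on side $i$, listed from $P_1$ if $i\in\{1,2\}$ and from $P_3$ if $i\in\{3,4\}$. Cutting along either diagonal, we find that the weight of the square is
\begin{equation}
\label{eq:Q}
Q(x_1,x_2,x_3,x_4)=\int\tau(x_1,x_4,z)\,\tau(x_2,x_3,z)\,dz=\int\tau'(x_1,x_2,z)\,\tau'(x_4,x_3,z)\,dz,
\end{equation}
where $\tau'$ is $\tau$ with both leg lists reversed. Put $q_{ij}=\langle Q,f_i\otimes f_i\otimes f_j\otimes f_j\rangle$. The first factorization gives
\[
q_{ij}=\int\Big(\int\tau(x,y,z)f_i(x)f_j(y)\,dx\,dy\Big)^2dz\geq0,
\]
and hence $\sum_jq_{ij}=\alpha_i$ by Parseval's identity. The second shows that $(q_{ij})$ is the Gram matrix of the functions $z\mapsto\int\tau'(x,y,z)f_i(x)f_i(y)\,dx\,dy$. Apply the Cauchy--Schwarz inequality for this Gram matrix to the indicator of $\{1,\ldots,n\}$ and to the indicators of finite sets exhausting the basis. We obtain
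\begin{equation}
\label{eq:cs}
(\alpha_1+\cdots+\alpha_n)^2\leq W_k\sum_{i,j\leq n}q_{ij}.
\end{equation}

\textit{Averaging.} Fix $n$ with $\alpha_n>0$. The functions $f_1,\ldots,f_n$ are bounded, because the kernel of $A$ is bounded. Regard $Q$ as a tile function with no corner variables. In the array defining $\|Q\|_{M,M}$, each side variable occurs in exactly two tiles, and as the same argument in both. Thus $\|Q\|_{M,M}$ is unchanged when an orthogonal map is applied to any one argument of $Q$.

Choose a uniformly random signed permutation of $f_1,\ldots,f_n$ and two independent random signs $\epsilon_1,\epsilon_2$. Let $O_l$ act by that signed permutation on the span of $f_1,\ldots,f_n$, and as multiplication by $\epsilon_l$ on its orthogonal complement. These maps preserve boundedness. The expectation of $O_1\otimes O_2$ is the orthogonal projection onto $\sum_{i\leq n}f_i\otimes f_i$. Apply $O_1\otimes O_2$ to the arguments $(x_1,x_2)$ of $Q$, and an independent copy to $(x_3,x_4)$. The average of the resulting tile functions is
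\[
\overline Q=\bar q\sum_{i,j\leq n}f_i\otimes f_i\otimes f_j\otimes f_j,\qquad\bar q=n^{-2}\sum_{i,j\leq n}q_{ij},
\]
and $\|\overline Q\|_{M,M}\leq\|Q\|_{M,M}$ by the triangle inequality. In the array for $\overline Q$, orthonormality forces the index $i$ to agree on the four tiles around each image of $P_1$. Likewise, $j$ agrees around each image of $P_3$. There are $M^2/2$ such points in total, so $\|\overline Q\|_{M,M}=\bar q\sqrt n$.

On the other hand, $\|Q\|_{M,M}^{M^2}$ is the partition function of the spin model on an $M\times M$ array of squares of area $2^{k+1}$, with opposite sides of the array identified and the corners of the squares deleted. Consider the plaquettes that touch neither the boundary of the array nor a deleted site. There are at least $M^2(2^{k+1}-4)-O(M)$ of them. Since $v\leq1$, the integrand is at most the product of $\Pi_v$ over these plaquettes. By \eqref{eq:plaq}, $\limsup_M\|Q\|_{M,M}\leq E_k$. We conclude that
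\begin{equation}
\label{eq:twirl}
\sum_{i,j\leq n}q_{ij}\leq n^{3/2}E_k.
\end{equation}

\textit{The recursion.} By \eqref{eq:cs} and \eqref{eq:twirl}, $\alpha_n^2\leq W_kE_k\,n^{-1/2}$ for all $n\geq1$. Also $\alpha_n\leq W_k/n$. Hence, for every integer $n\geq0$,
\[
\sum_i\alpha_i^2\leq2W_kE_k\sqrt n+\frac{W_k^2}{n+1}.
\]
Taking $n=\lfloor(W_k/E_k)^{2/3}\rfloor$ and using \eqref{eq:next} proves \eqref{eq:rec}.

In terms of $u_k=\log W_k-2^{k+1}p$, inequality \eqref{eq:rec} reads
\[
u_{k+1}\leq\tfrac43u_k+\log3+\tfrac83|p|.
\]
Since $W_1\leq1$, we have $u_1\leq4|p|$, and so $u_k\leq C(1+|p|)(4/3)^k$.

Finally, let $m=2^j$ and $k=2j-1$, so that the square has side $m$. After one site is deleted, the partition function $\|\Pi_v\|_{m,m}^{m^2}$ becomes the integral of $Q$ with opposite sides identified. By \eqref{eq:Q} this is $\int\tau(x,y,z)\tau(\bar y,\bar x,z)$, where the bar reverses a list. By the Cauchy--Schwarz inequality it is at most $W_k$. Thus $m^2\log\|\Pi_v\|_{m,m}\leq pm^2+u_k$, and $(4/3)^k\leq m^\gamma$.
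\end{proof}

The last lemma removes the offset. Part (b) uses the following inequality of \cite{bz03}: if $A$ is positive semidefinite, $B$ is self-adjoint and $q\geq2$, then
\begin{equation}
\label{eq:bz}
\|A+iB\|_q^2\leq\|A\|_q^2+2^{1-2/q}\|B\|_q^2.
\end{equation}

\begin{lemma}
\label{lem:offset}
Let $H\geq1$ and $\eta>0$. Let $K(z)$ be an operator-valued function, analytic near the disc $|z|\leq H$, with $K(0)\geq0$, $K(0)\neq0$ and $K(t)^*=K(-t)$ for real $t$.
\begin{itemize}
\item[(a)] If $\eta\leq1$ and $\|K(z)\|\leq\|K(0)\|e^{\eta+(\re z)^2}$ on the disc, then
\[
\|K(t)\|\leq\|K(0)\|\exp\{(1+C\sqrt\eta)\,t^2\},\qquad t\in[-H,H],
\]
where $C$ is an absolute constant.
\item[(b)] If $q\geq2$ and $\|K(z)\|_q\leq\|K(0)\|_q\,e^{\eta+(\re z)^2}<\infty$ on the disc, then $\|K(t)\|_q\leq\|K(0)\|_q\,e^{C_\eta t^2}$ on $[-H,H]$, where $C_\eta$ depends only on $\eta$.
\end{itemize}
\end{lemma}

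\begin{proof}
Write $K(z)=\sum_jK_jz^j$, and normalize so that $K_0$ has norm one in the relevant norm. By Cauchy's estimate, all $K_j$ have norm at most $e^{\eta+1}$. The even coefficients are self-adjoint and the odd ones are skew-adjoint. It is enough to consider $t>0$.

(a) All constants in this part are absolute. For $t\leq1/2$, we have $K(t)=A+iB$ with self-adjoint
\[
A=K_0+t^2K_2+O(t^4),\qquad B=tB_1+O(t^3),\qquad B_1=-iK_1.
\]
The block operators
\[
\begin{pmatrix}A&B\\B&-A\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}0&K(t)\\K(t)^*&0\end{pmatrix}
\]
are unitarily equivalent, so $\|K(t)\|$ is the top of the spectrum of the first. Put
\[
D=K_2+B_1(1+K_0)^{-1}B_1,\qquad\Phi(u)=\sup\operatorname{spec}(K_0+uD).
\]
The function $\Phi$ is convex, and $|\Phi(u)-1|\leq\|D\|\,|u|$.

Suppose that $|\lambda-1|\leq(\|D\|+1)t^2$ and that $t$ is small. Since $K_0\geq0$, we have $\lambda+A\geq1/2$. Taking a Schur complement, $\lambda\geq\|K(t)\|$ if and only if
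\[
\lambda\geq A+B(\lambda+A)^{-1}B=K_0+t^2D+O(t^4).
\]
We apply this to $\lambda=\Phi(t^2)\pm C't^4$, with $C'$ larger than the constant in the error term. It follows that, for some absolute $t_0\in(0,1/2]$,
\[
\big|\,\|K(t)\|-\Phi(t^2)\big|\leq C't^4,\qquad0<t\leq t_0.
\]
By convexity of $\Phi$, for $0<s\leq t\leq t_0$,
\[
\|K(s)\|-1\leq\frac{s^2}{t^2}\big(\|K(t)\|-1\big)+2C's^2t^2.
\]
Choose $t=t_0\eta^{1/4}$. The hypothesis gives $\|K(t)\|-1\leq e^{\eta+t^2}-1\leq t^2+C\eta$. Therefore $\|K(s)\|\leq1+(1+C\sqrt\eta)s^2$ for $s\leq t$. For $t<s\leq H$ we have $\eta\leq t_0^{-2}\sqrt\eta\,s^2$, and the claim follows directly from the hypothesis.

(b) For $t\leq1/2$, inequality \eqref{eq:bz} gives
\[
\|K(t)\|_q\leq\|K_0+tK_1\|_q+2e^{\eta+1}t^2\leq\big(1+2e^{2\eta+2}t^2\big)^{1/2}+2e^{\eta+1}t^2.
\]
For $t>1/2$, use the hypothesis and $\eta\leq4\eta t^2$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

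\textit{Step 1: the ring at zero field.} Let $m$ be a large power of two and let $N=m^3$. Apply Lemma \ref{lem:size} to $v(s,t)=w(s-t)$ and the uniform probability measure on $S_N$. Then $\int\Pi_v\geq c|S_N|^{-4}$, so $|p|\leq C\log m$. Normalizing the measure divides every $\|\Pi_v\|_{n,m}$ by $|S_N|$. By Lemma \ref{lem:chess},
\[
\|T_m^N\|^{1/m}\leq|S_N|\,\|\Pi_v\|_{m,m},\qquad|S_N|\,e^p\leq\|T_{2m}^N\|^{1/(2m)}\leq\|T_{2m}\|^{1/(2m)}.
\]
Recall that $\rho_m(0)=\|T_m\|^{2/m}$. Lemma \ref{lem:basic}(c), Lemma \ref{lem:size} and $\gamma<5/6$ now give
\begin{equation}
\label{eq:zero}
\rho_m(0)\leq\rho_{2m}(0)\exp(Cm^{-7/6}).
\end{equation}

\textit{Step 2: the ring in a field.} Say that $Y\geq a^{-2}$ is valid for $m$ if \eqref{eq:goal} holds for all $|h|\leq a$. Suppose that for some $\eta\leq1$ and $Y\geq a^{-2}$,
\begin{equation}
\label{eq:hyp}
\|K_L(h)\|\leq\|K_L(0)\|\exp(\eta+LYh^2),\qquad|h|\leq a.
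\end{equation}
By \eqref{eq:K}, Lemma \ref{lem:offset}(a) applies to $z\mapsto K_L(z/\sqrt{LY})$ with $H=a\sqrt{LY}\geq1$. It shows that $(1+C\sqrt\eta)Y$ is valid for $L$.

For each fixed $L$, continuity of $K_L$ gives \eqref{eq:hyp} with $\eta=1$ and some large $Y$. So every $L$ has a valid constant. Next, let $Y$ be valid for a large power of two $m$, and let $L\in[m,2m]$ be even. By Lemma \ref{lem:basic}(a) and \eqref{eq:zero},
\[
\rho_L(h)\leq\rho_m(h)\leq\rho_m(0)\,e^{Yh^2}\leq\rho_{2m}(0)\,e^{Cm^{-7/6}+Yh^2}\leq\rho_L(0)\,e^{Cm^{-7/6}+Yh^2}.
\]
This is \eqref{eq:hyp} with $\eta=2Cm^{-1/6}\leq1$. Hence $(1+Cm^{-1/12})Y$ is valid for $L$. The product of these factors over all powers of two is finite, so a single constant $Y$ is valid for every even $L\geq4$.

\textit{Step 3: from the ring to the torus.} Put $q=L/2$. We claim that for all sufficiently large $N$, depending on $L$,
\begin{equation}
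\label{eq:schatten}
\|K_L^N(h)\|_q\leq\|K_L^N(0)\|_q\,e^{CLh^2},\qquad|h|\leq a.
\end{equation}
By (F1) and Lemma \ref{lem:basic}(c), with $N_1=L^3$,
\[
Z_L(0)\geq\frac{Z_L^{N_1}}{|S_{N_1}|}\geq\frac{\|T_L^{N_1}\|^L}{|S_{N_1}|}\geq cL^{-3}\|T_L\|^L.
\]
This argument needs $L$ large. For the finitely many remaining $L$, the final bound holds because $Z_L(0)>0$. Using (F1) again, for large $N$,
\[
\|K_L^N(0)\|_q^q=Z_L^N\geq c\,|S_N|L^{-3}\|K_L(0)\|^q.
\]
For $|z|\leq a$, (F2) gives $\|K_L^N(z)\|_2^2\leq\|T_L^N(z)\|^2\|T_L^N(z)\|_2^2\leq|S_N|C^L$. Together with \eqref{eq:K} and Step 2, this yields
\[
\|K_L^N(z)\|_q^q\leq\|K_L(\re z)\|^{q-2}\|K_L^N(z)\|_2^2\leq|S_N|C^L\|K_L(0)\|^{q-2}e^{qLY(\re z)^2}.
\]
Divide the last two displays, use $\|K_L(0)\|\geq c^L$, and take $q$-th roots. We get
\[
\|K_L^N(z)\|_q\leq\|K_L^N(0)\|_q\exp\{C+LY(\re z)^2\}.
\]
Lemma \ref{lem:offset}(b), with the same rescaling as in Step 2, proves \eqref{eq:schatten}.

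\textit{Step 4: the tilt.} By symmetry, assume that $|b_1|\geq|b_2|$. For $\beta\in G$, let $U_\beta$ be the contraction of $L^2(S_N^L)$ defined by $U_\beta f(s)=f(s-\beta\mathbf1)$, where $f$ is extended by zero and $\mathbf1=(1,\ldots,1)$. If $X$ is a product of at least two Hilbert--Schmidt integral operators, then
\[
\tr(XU_\beta)=\int X(s,s+\beta\mathbf1)\,ds,
\]
where the integral is over those $s$ for which both arguments lie in $S_N^L$.

First we transfer from row to row. Define $R$ like $T_L^N$, but with $s_L=s_0+b_1$ and $t_L=t_0+b_1$ in \eqref{eq:T}. The operator $R$ is self-adjoint and $L$ is even, so $\tr(R^LU_{b_2})\leq\tr R^L$. Dividing by $|S_N|$ and using (F1), we obtain $Z_L(b)\leq Z_L(b_1,0)$.

Next we transfer from column to column. The kernel of $K_L^N(h)^q$ is that of $(T_L^N)^L$ multiplied by $\exp\{h\sum_y(t_y-s_y)\}$. By H\"older's inequality and \eqref{eq:schatten},
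\[
e^{hLb_1}\tr\big((T_L^N)^LU_{b_1}\big)=\tr\big(K_L^N(h)^qU_{b_1}\big)\leq\|K_L^N(h)\|_q^q\leq Z_L^N\,e^{CL^2h^2}.
\]
Dividing by $|S_N|$ and using (F1) once more gives
\[
Z_L(b)\leq Z_L(0)\exp(CL^2h^2-hLb_1),\qquad|h|\leq a.
\]
Choose $h$ with the sign of $b_1$ and with $|h|=\min\{|b_1|/(2CL),a\}$. The exponent is then at most $-|h|L|b_1|/2$. Since $|b_1|\geq|b|/\sqrt2$, the theorem follows. \qed

\section{Proof of Theorem \ref{thm2}}

Let $g:\T_L\to[-a,a]$ vanish whenever $x_1$ is odd, and note that
\[
2\nabla_1\psi(x)=\tfrac12\big\{\varphi(x+2e_1)-\varphi(x)\big\}+\tfrac12\big\{\varphi(x+2e_1+e_2)-\varphi(x+e_2)\big\}.
\]
Let $Z^N(g)$ be the partition function with heights in $S_N$ and the additional factor $\exp\{\sum_x2g(x)\nabla_1\psi(x)\}$. Transferring from row to row, $Z^N(g)=\tr\prod_yR_y$, where
\[
R_y(s,t)=T_L^N(s,t)\exp\Big\{\tfrac12\sum_jg(2j,y)\,(s_{2j+2}-s_{2j}+t_{2j+2}-t_{2j})\Big\}.
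\]
Each $R_y$ is self-adjoint, so H\"older's inequality gives $Z^N(g)\leq\prod_y(\tr R_y^L)^{1/L}$. In $\tr R_y^L$ the field is the same in every row. We may therefore evaluate it from column to column. By H\"older's inequality and \eqref{eq:schatten},
\[
\tr R_y^L=\tr\prod_{j=1}^{q}K_L^N(g(2j,y))\leq\prod_{j=1}^q\|K_L^N(g(2j,y))\|_q\leq Z_L^N\exp\Big\{CL\sum_jg(2j,y)^2\Big\}.
\]
Combining these bounds and using (F1), we obtain
\[
\E\exp\Big\{\sum_x2g(x)\nabla_1\psi(x)\Big\}\leq\exp\Big\{C\sum_xg(x)^2\Big\}.
\]
By symmetry, the same bound holds for each of the four choices of a direction $i$ and of a parity of $x_i$. Split the sum in \eqref{eq:gd} into these four classes and apply H\"older's inequality with exponent four. This proves \eqref{eq:gd}.

Next we bound a single increment. For an edge $e$ of a plaquette, $\Pi_w\,e^{a|\nabla_e\varphi|/2}\leq\Pi_\omega$. With heights in $S_N$, Lemma \ref{lem:chess} bounds the expectation of $e^{a|\nabla_e\varphi|/2}$ by $\|\Pi_\omega\|_{L,L}/\|\Pi_w\|_{L,L}$. For large $N$, (F1), (F2) and Lemma \ref{lem:basic}(b) give
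\[
\|\Pi_\omega\|_{L,L}^{L^2}\leq|S_N|C^{L^2},\qquad\|\Pi_w\|_{L,L}^{L^2}=Z_L^N\geq|S_N|c^{L^2}.
\]
Letting $N\to\infty$, we find $\E e^{a|\nabla_e\varphi|/2}\leq C$. Consequently,
\begin{equation}
\label{eq:local}
P(|\varphi(x)-\psi(x)|\geq t)\leq Ce^{-ct}\qquad\text{for all }x\text{ and }t>0.
\end{equation}

Finally, let $\theta$ be the unit electrical current from $0$ to $x$ in $\T_L$. Then
\[
\psi(x)-\psi(0)=\sum_{y,i}\theta_i(y)\nabla_i\psi(y).
\]
We have $|\theta_i(y)|\leq1$, and $\sum_{y,i}\theta_i(y)^2$ is the effective resistance, which is at most $C\log(2+\|x\|)$. By \eqref{eq:gd},
\[
\E e^{\lambda(\psi(x)-\psi(0))}\leq\exp\{C\lambda^2\log(2+\|x\|)\},\qquad|\lambda|\leq a/2.
\]
Chernoff's bound, together with \eqref{eq:local} at $0$ and at $x$, gives \eqref{eq:tail}. A union bound then shows that $P(\max_x|\varphi(x)|\geq t)\leq CL^2e^{-ct}$ for $t\geq\log L$. Integrating over $t$ gives the bound on the expected maximum. \qed

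\end{document}
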